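\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=2cm,right=2cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lema}{Lemma}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\LL{{\cal L}}
\def\GG{{\cal G}}
\def\va{\varepsilon}
\def\con{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\tr}{tr}

\title{\bf Phase Transition for One-Dimensional Spatial Random Permutations with Heavy-Tailed Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random permutations of the one-dimensional lattice in which a jump of size $x$ has weight $(1+|x|/W)^{-1-\alpha}$. For $\alpha<1$ we prove a phase transition: the mean cycle length is bounded for small $W$, while macroscopic cycles appear for large $W$. For $1<\alpha<2$ the mean cycle length is of order $W^{\alpha/(\alpha-1)}$. In the borderline case $\alpha=1$ it equals $\exp((\pi^2+o(1))W)$, and we compute the limiting probability that two points share a cycle on this exponential scale. The proofs use an exact ferromagnetic representation, valid for all completely monotone jump weights.
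\\
AMS subject classifications: Primary 60K35, 82B20, secondary 60C05, 82B26\\
Keywords: spatial random permutations, macroscopic cycles, long-range interactions
\end{abstract}

\section{Introduction}

The subject of this paper is the cycle structure of a random permutation $\pi$ of a lattice, chosen with probability proportional to
\[
\prod_x q(\pi(x)-x),
\]
where $q$ is a symmetric probability distribution.

Such permutations come from Feynman's description of the Bose gas \cite{Fe}, in which condensation is signalled by long cycles. If the positions of the points are integrated out, the model is an ideal gas and can be solved \cite{Su,BU1,BU2}. Macroscopic cycles then appear exactly when the density exceeds
\[
g=\sum_{j\ge1}q^{*j}(0).
\]
This can happen on the line. Betz and Ueltschi \cite{BU2} give the example $q(x)\propto(1+|x|)^{-\gamma}$ with $1<\gamma<2$.

When the points are fixed on a lattice, as in \cite{GRU,BU1}, the exact solution is lost. Biskup and Richthammer \cite[Section 1.2]{BR} ask under what conditions infinite cycles occur. They answer the question on the line for $q=e^{-U}$ with $U$ strictly convex and superlinear. There is then no phase transition, and infinite cycles can only be forced by the boundary condition. Their method does not reach linear or slower growth of $U$. We answer the question for power-law jumps, where $U$ grows logarithmically, and we find the size of the cycles in each regime.

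Let us fix the setting. A probability distribution $q$ on $\Z$ is called \emph{completely monotone} if $q(x)=\int_{(0,1)}r^{|x|}\mu(dr)$ for some measure $\mu$. For even $n\ge4$ let $V=\Z/n\Z$, let $|x|$ be the distance from $x$ to $0$ in $V$, and put $q_n(x)=\sum_jq(x+jn)$. We consider the measure
\[
\P_n(\pi)=\frac1{Z_n}\prod_{x\in V}q_n(\pi(x)-x)
\]
on permutations of $V$. We write $x\con y$ if $x$ and $y$ lie in the same cycle. Then
\[
\chi_n=\sum_{x\in V}\P_n(0\con x)
\]
is the mean length of the cycle through $0$. If $\liminf\chi_n/n>0$, this cycle has length at least $cn$ with probability at least $c$, for some $c>0$, and we say that there are \emph{macroscopic cycles}.

Our first result compares the lattice with the ideal gas at density one.

\begin{theo}\label{thmA}
Let $q$ be completely monotone.
\begin{enumerate}
\item[(i)] If $g=\infty$, that is, if the random walk with step law $q$ is recurrent, then $\chi_n/n\to0$.
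\item[(ii)] If $g<1$, then there are macroscopic cycles. Moreover, uniformly in $x\ne y$,
\[
\tfrac12-100g-o(1)\le\P_n(x\con y)\le\tfrac12\qquad(n\to\infty).
\]
\item[(iii)] If $q(0)>1/2$, then $\sup_n\chi_n<\infty$.
\end{enumerate}
\end{theo}

The main example is
\begin{equation}\label{power}
q(x)\propto(1+|x|/W)^{-1-\alpha},\qquad 0<\alpha<2,\quad W>0.
\end{equation}
It is completely monotone, since $(1+x)^{-1-\alpha}$ is a multiple of $\int_0^\infty s^\alpha e^{-s}e^{-sx}ds$. Let $\chi^-(W)$ and $\chi^+(W)$ be the lower and upper limits of $\chi_n$.

\begin{theo}\label{thmB}
Let $q$ be given by \eqref{power}. Below $c,C>0$ depend only on $\alpha$.
\begin{enumerate}
\item[(i)] Let $\alpha<1$. Then $\chi^+(W)<\infty$ for all small $W$. For all large $W$ there are macroscopic cycles, and $\liminf_n\chi_n/n\ge1/2-C/W$.
\item[(ii)] Let $\alpha=1$. Then $\chi^+(W)<\infty$ for every $W\ge1$, and
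\[
\lim_{W\to\infty}\frac{\log\chi^\pm(W)}{W}=\pi^2.
\]
\item[(iii)] Let $1<\alpha<2$, $W\ge1$ and $\xi=W^{\alpha/(\alpha-1)}$. Then $\P_n(0\con x)\le C(1+|x|/\xi)^{-3/2}$ and
\[
c\,\xi\le\chi^-(W)\le\chi^+(W)\le C\xi .
\]
\end{enumerate}
\end{theo}

In the Cauchy case $\alpha=1$ we also describe how the cycle thins out with distance.

\begin{theo}\label{thmC}
Let $\alpha=1$ and let $L=L(W)$ be integers with $W^{-1}\log L\to t\in(0,\infty)$. Then
\[
\lim_{W\to\infty}\limsup_{n\to\infty}\Big|\frac1{L^2}\sum_{x,y=1}^L\P_n(x\con y)-\frac12\Big(1-\frac t{\pi^2}\Big)_+^4\Big|=0 .
\]
\end{theo}

\paragraph{Remarks} We now relate these statements to earlier work and indicate their limits.

1. The results pass to infinite volume. We shall see that $\P_n(\pi(0)=x)\le q_n(x)/q(0)$, and the same bound holds for $\pi^{-1}$. Hence subsequential local limits of $\P_n$ exist and are supported on permutations of $\Z$. If $\chi^+<\infty$, all their cycles are finite. If there are macroscopic cycles, the cycle of $0$ is infinite with positive probability. To our knowledge Theorem \ref{thmB}(i) is the first proof of a phase transition for permutations of $\Z$ with product weights. Long cycles were obtained earlier by reflection positivity for nearest-neighbour models in dimension $d\ge3$ \cite{Ta,QT}.

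2. Fyodorov and Muirhead \cite{FM} studied the weights $e^{-|x|/W}$, in analogy with random band matrices. For the weights $e^{-|x/W|^p}$, $p\ge1$, Drogin and Hern\'andez \cite{DH} recently proved localization of the cycles on the scale $W^3$. Neither paper covers heavy tails. The exponent in Theorem \ref{thmB}(iii) is the one predicted for power-law band matrices \cite{MF}. Those matrices are predicted to be critical at $\alpha=1$, whereas the cycles turn out to have finite mean length there.

3. The ideal gas heuristic estimates the cycle length by the time $T$ at which $\sum_{j\le T}q^{*j}(0)$ reaches $1$. It gives the right order for $1<\alpha<2$. For $\alpha=1$ it gives $\exp((\pi^2/2+o(1))W)$, and the true answer is the square of this.

4. Gaussian integrals for permanents were applied to spatial permutations in \cite{FM}. Relations between loop connectivity and spin correlations, similar to our Proposition \ref{repr}, appear in \cite{QT,EL}. Our starting point is that for completely monotone $q$ the Gaussian integral is a reflection positive ferromagnet. For the inverse-square rotor chain, exponential growth of the susceptibility was predicted by renormalization group calculations \cite{Ko,HZ}. Spohn and Zwerger \cite{SZ} proved its finiteness from a power-law bound and a Simon-type inequality, and we follow them in that step. The classical estimates do not give the constant $\pi^2$; the infrared bound misses it by a factor of two. Sections \ref{tool} and \ref{cauchy} are devoted to it.

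5. We do not prove that there is a single threshold in $W$ for $\alpha<1$, nor that the macroscopic cycles follow the Poisson--Dirichlet law. Complete monotonicity is essential for our method.

\paragraph{}
Section \ref{spin} contains the spin representation and the general estimates. In Section \ref{rec} we prove Theorem \ref{thmA} and all of Theorem \ref{thmB} except the limit in (ii). Section \ref{tool} gives the main tool for $\alpha=1$, a bound on the magnetization that is uniform in the boundary condition. In Section \ref{cauchy} we prove a matching lower bound and complete the proofs.

\section{A spin representation of the cycle structure}\label{spin}

\subsection{Notation and preliminaries}

We write $\avg$ for an arithmetic mean and $(f,h)=\sum_xf(x)h(x)$. Sums over $\{u,v\}$ run over unordered pairs of distinct sites. Let $\hat q(k)=\sum_xq(x)\cos kx$ and $\psi=1/\hat q-1$.

\begin{lema}\label{kernel}
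If $q$ is completely monotone, then $\hat q>0$ and $\psi$ is strictly increasing on $[0,\pi]$. There are $b\ge0$ and a measure $\sigma$ on $(0,1)$ such that
\[
\psi(k)=\sum_{x\ne0}J(x)(1-\cos kx),\qquad J(x)=b1_{\{|x|=1\}}+\int r^{|x|}\sigma(dr),\qquad\sum_{x\neq 0}J(x)<\infty.
\]
\end{lema}

\begin{proof}
Put $s=1-\cos k$ and $t=(1-r)^2/(2r)$. The distribution $p_t(x)=\frac{1-r}{1+r}r^{|x|}$ has Fourier transform $t/(t+s)$. Thus $\hat q=F(s)$, where $F$ is a mixture of the functions $t/(t+s)$. So $F$ is a strictly decreasing Stieltjes function with $F(0)=1$. The reciprocal of a nonzero Stieltjes function is a complete Bernstein function \cite[Theorem 7.3]{SSV}, which means here that
\[
\frac1{F(s)}=1+2bs+\int_{(0,\infty)}\frac s{s+t}\,\nu(dt)
\]
for some $b\ge0$ and some measure $\nu$. Since $s/(s+t)=\sum_xp_t(x)(1-\cos kx)$, the formula for $\psi$ follows. Finally $\sum J=\frac1{2\pi}\int_{-\pi}^\pi\psi<\infty$.
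\end{proof}

In particular $g=\frac1{2\pi}\int_{-\pi}^{\pi}dk/\psi(k)$. Let $J_n$ be the periodization of $J$, and define
\[
Q(x,y)=q_n(x-y),\qquad(\LL f)(x)=\sum_{y\ne x}J_n(x-y)(f(x)-f(y)).
\]
These matrices have eigenvalues $\hat q(k)$ and $\psi(k)$, where $k\in\frac{2\pi}n\Z\cap(-\pi,\pi]$. Hence $Q^{-1}=I+\LL$.

Let $\E$ denote expectation for the circular complex Gaussian field $\phi_x=\rho_xe^{i\theta_x}$ with $\E\phi_x\bar\phi_y=Q(x,y)$. By Wick's formula, $\E\prod_i\phi_{x_i}\bar\phi_{y_i}$ is the permanent of $(Q(x_i,y_j))_{i,j}$. In particular $Z_n=\E\prod_z\rho_z^2$. Define
\[
\av{F}=Z_n^{-1}\E\Big[F\prod_z\rho_z^2\Big].
\]
This probability measure has density proportional to
\begin{equation}\label{density}
\exp\Big(-\sum_{\{u,v\}}J_n(u-v)|\phi_u-\phi_v|^2\Big)\prod_z\rho_z^2e^{-\rho_z^2}.
\end{equation}
Given the moduli $\rho$, the angles form a plane rotor model with Hamiltonian
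\[
H=-\sum_{\{u,v\}}K_{uv}\cos(\theta_u-\theta_v),\qquad K_{uv}=2J_n(u-v)\rho_u\rho_v .
\]
We put $S(x,y)=\av{\phi_x\bar\phi_y}$ and $m_B=\avg_{x\in B}\phi_x$.

\begin{prop}\label{repr}
For $x\ne y$ we have $\P_n(x\con y)=\frac12\av{\cos2(\theta_x-\theta_y)}$.
\end{prop}

\begin{proof}
We have $Z_n\av{\cos2(\theta_x-\theta_y)}=\E[\phi_x^2\bar\phi_y^2\prod_{z\ne x,y}\rho_z^2]$. A term of its Wick expansion consists of an ordered pair of paths from $x$ to $y$ with disjoint interiors, a permutation of the remaining sites, and one of two assignments of the copies of $y$ to the paths. Reverse the second path. This preserves the weight, because $Q$ is symmetric, and produces a permutation with $x\con y$. Each such permutation arises exactly twice.
\end{proof}

We shall use three classical results.

\smallskip\noindent{\bf Ginibre's inequalities} \cite{Gi}. {\it In a plane rotor model with nonnegative couplings, the functions $\cos(a,\theta)$, $a\in\Z^V$, have nonnegative means and covariances.}

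\smallskip
Thus $\av{\cos j(\theta_x-\theta_y)\,|\,\rho}$ lies in $[0,1]$ and is nondecreasing in $\rho$. The logarithm of the rotor partition function has nonnegative mixed derivatives in $\rho_u,\rho_v$ for $u\ne v$. So the law of $\rho$ satisfies the FKG inequality \cite{Pr}, and it still does after a change of the single-site weights. In particular $S\ge0$, and for every integrable nonincreasing function $w\ge0$ of $\rho$,
\begin{equation}\label{fkg}
\av{\phi_x\bar\phi_y\,w}\le S(x,y)\av{w}.
\end{equation}

\smallskip\noindent{\bf Gaussian domination} \cite{FILS}. {\it Consider a measure of the form \eqref{density} for which $(J_n(x+y-1))_{1\le x,y\le n/2}$ is positive semidefinite. Then for every real $f$ with $\sum f=0$ and every complex $e$ with $|e|=1$,}
\begin{equation}\label{gd}
\av{\exp(f,\phi^e)}\le\exp\big(\tfrac14(f,\LL^{-1}f)\big),\qquad\phi^e={\rm Re}(\bar e\phi).
\end{equation}

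The hypothesis holds by Lemma \ref{kernel}, since the periodization of $r^{|x|}$ is $(r^x+r^{n-x})/(1-r^n)$ for $0<x<n$. Expanding \eqref{gd} to second order and adding two orthogonal directions gives the infrared bound
\begin{equation}\label{ir}
\av{|(f,\phi)|^2}\le(f,\LL^{-1}f)=\frac1n\sum_{k\ne0}\frac{|\hat f(k)|^2}{\psi(k)}.
\end{equation}

\smallskip\noindent{\bf The random walk representation} \cite{BFS,Dy}. {\it Let $X$ be the walk on $V$ with generator $-\LL$, with expectation $E_x$ and local times $\ell_s\in\R_+^V$. For a polynomial $F$ on $\R^V$ and $j\in\{1,2\}$,}
\begin{equation}\label{bfs}
\E\big[(\phi_x\bar\phi_y)^jF(\rho^2)\big]=j\int_0^\infty e^{-s}E_x\Big[1_{\{X_s=y\}}\E\big[(\phi_x\bar\phi_y)^{j-1}F(\rho^2+\ell_s)\big]\Big]ds .
\end{equation}

For $F(u)=e^{-(t,u)}$ this is Wick's formula together with the Feynman--Kac formula for $(I+\LL+{\rm diag}\,t)^{-1}$. Differentiation at $t=0$ gives all polynomials.

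\subsection{Estimates for the moduli and the angles}

Let $G(x,y)=\av{\phi_x^{-1}\bar\phi_y^{-1}}$. By Wick's formula, $Z_nG(x,y)$ is the permanent of $Q$ with row $x$ and column $y$ deleted. Hence $\P_n(\pi(x)=y)=Q(x,y)G(x,y)$. The matrix $G$ is real, translation invariant and positive semidefinite. Therefore
\begin{equation}\label{G}
\tr(GQ)=n,\qquad 0\le G(x,y)\le G(0,0)\le1/q(0).
\end{equation}
This proves the bound quoted in Remark 1.

\begin{lema}\label{moduli}
We have $1\le\av{\rho_0^2}\le1+q_n(0)$. If $0\le t_z\le t<1$ for all $z$, then
\begin{equation}\label{expmom}
\Big\langle\exp\sum_zt_z\rho_z^2\Big\rangle\le\exp\Big(\frac{1+q_n(0)}{1-t}\sum_zt_z\Big).
\end{equation}
\end{lema}

\begin{proof}
Expanding the permanent $Z_nS(x,y)$ along its extra row and column gives $S=Q+QGQ$. Since $Q^2\le Q$, \eqref{G} yields $\tr S\le\tr Q+n$, which is the upper bound. Also $\tr((I+\LL)S)=\tr(I+GQ)=2n$, while $\tr(\LL S)\le n-1$ by \eqref{ir}. This gives the lower bound.

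Now tilt the measure by $\exp(t\sum_z\rho_z^2)$. Under the tilted measure, $\sqrt{1-t}\,\phi$ is our field with $Q$ replaced by $(I+\LL/(1-t))^{-1}\le Q$. The argument for the upper bound shows that the tilted mean of $\rho_z^2$ is at most $(1+q_n(0))/(1-t)$. By FKG, the same bound holds for the tilt $\exp(s\sum t_z\rho_z^2)$ with $s\in[0,1]$. Integrating the derivative of $\log\av{\exp(s\sum t_z\rho_z^2)}$ over $s$ proves \eqref{expmom}.
\end{proof}

In particular $\av{e^{\rho_0^2/2}}\le e^2$. If $8q_n(0)\le\va\le1$, then for every $B\subset V$,
\begin{equation}\label{block}
\Big\langle\exp\Big(\frac\va8\sum_{z\in B}\big(\rho_z^2-1-\frac\va2\big)\Big)\Big\rangle\le1 .
\end{equation}

The next lemma is the complex rotation of McBryan and Spencer \cite{MS}, applied with the moduli fixed.

\begin{lema}\label{ms}
For $a:V\to\R$ put $t_u=\sum_{v\neq u}J_n(u-v)(\cosh(a_u-a_v)-1)$. If $\max t_u\le1/2$, then for $j\ge1$,
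\[
\av{\cos j(\theta_0-\theta_x)}\le\exp\Big(-j(a_x-a_0)+4\sum_ut_u\Big).
\]
\end{lema}

\begin{proof}
Condition on $\rho$ and shift the contours by $\theta_z\mapsto\theta_z-ia_z$. Taking absolute values bounds the conditional mean of $e^{ij(\theta_0-\theta_x)}$ by
\[
e^{-j(a_x-a_0)}\exp\sum_{\{u,v\}}K_{uv}(\cosh(a_u-a_v)-1)\le e^{-j(a_x-a_0)}\exp\sum_ut_u\rho_u^2 .
\]
It remains to apply \eqref{expmom} with $t=1/2$.
\end{proof}

We also need a finite-size criterion of Simon's type \cite{Si}. We derive it from \eqref{bfs}, as in \cite{BFS}.

\begin{lema}\label{simon}
Let $0\in\Lambda\subset V$ and $\kappa(\Lambda)=\sum_{u\in\Lambda,\,v\notin\Lambda}S(0,u)J_n(u-v)$. If $\kappa(\Lambda)\le1/2$, then $\chi_n\le1+4|\Lambda|/q(0)$.
\end{lema}

\begin{proof}
Let $x\ne y$ and $F(u)=\prod_{z\ne x,y}u_z$. For $\ell\in\R_+^V$ the function $F(\rho^2+\ell)/\prod_z\rho_z^2$ is nonincreasing in $\rho$. So \eqref{fkg} gives $\E[\phi_x\bar\phi_yF(\rho^2+\ell)]\le S(x,y)\E F(\rho^2+\ell)$. Using Proposition \ref{repr} and \eqref{bfs}, first with $j=2$ and then with $j=1$, we get
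\[
\P_n(x\con y)\le S(x,y)\,Z_n^{-1}\E[\phi_x\bar\phi_yF(\rho^2)]=S(x,y)G(y,x)\le S(x,y)/q(0).
\]

Next put $N(\ell)=Z_n^{-1}\E\prod_z(\rho_z^2+\ell_z)$, and let $T$ be the exit time of $X$ from $\Lambda$. For $x\notin\Lambda$ apply \eqref{bfs} with $j=1$, then the strong Markov property at $T$, and then \eqref{bfs} again. Since $\prod_z(1+\ell_z/\rho_z^2)$ is nonincreasing in $\rho$, \eqref{fkg} gives
\[
S(0,x)\le E_0\big[e^{-T}N(\ell_T)S(X_T,x)\big].
\]
For $v\notin\Lambda$,
\[
E_0\big[e^{-T}N(\ell_T)1_{\{X_T=v\}}\big]=\sum_{u\in\Lambda}J_n(u-v)\int_0^\infty e^{-s}E_0\big[1_{\{X_s=u,\,T>s\}}N(\ell_s)\big]ds\le\sum_{u\in\Lambda}J_n(u-v)S(0,u).
\]
Since $S\le2$, summing over $x$ gives $\sum_xS(0,x)\le2|\Lambda|+\kappa(\Lambda)\sum_xS(0,x)$. The claim follows.
\end{proof}

\section{Recurrence and transience criteria}\label{rec}

\subsection{Completely monotone jumps}

\begin{proof}[Proof of Theorem \ref{thmA}]
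(i) Since $\int dk/\psi=\infty$, the walk on $\Z$ with jump rates $J$ is recurrent. Hence for every $\delta>0$ there is a finitely supported $h:\Z\to[0,1]$ with $h(0)=1$ and $\sum_{\{u,v\}}J(u-v)(h_u-h_v)^2\le\delta$. For large $n$ we regard $h$ as a function on $V$; as $h\ge0$, this does not increase its energy. For $a=\lambda(1-h)$ we have $\sum t_u\le\lambda^2e^\lambda\delta$. Choose $\delta$ so that this is at most $1/2$. Then Lemma \ref{ms} and Proposition \ref{repr} give $\P_n(0\con x)\le e^{2-2\lambda}$ outside the support of $h$. Since $\lambda$ is arbitrary, $\chi_n/n\to0$.

(ii) The function $1/\psi$ decreases on $(0,\pi]$, so its Riemann sums over $k\neq0$ are bounded by its integral. By \eqref{ir} and Lemma \ref{moduli},
\begin{equation}\label{lro}
\av{|\phi_0-m_V|^2}\le g,\qquad\av{|m_V|^2}=\av{\rho_0^2}-\av{|\phi_0-m_V|^2}\ge1-g .
\end{equation}
Let $\eta_x=\avg_{0\le j<R}\phi_{x+j}$. In the same way,
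\[
\av{|\eta_0-m_V|^2}\le\frac1{2\pi}\int_{-\pi}^\pi\min\Big\{1,\frac{\pi^2}{R^2k^2}\Big\}\frac{dk}{\psi(k)}.
\]
Fix $R$ so large that the right-hand side is at most $(1-g)/2$. Since $\avg_x\eta_x^2=m_V^2+\avg_x(\eta_x-m_V)^2$, we obtain $\av{|\avg_x\eta_x^2|}\ge(1-g)/2$.

The sequence $q(0),q(1),\ldots$ is decreasing and log-convex. Hence $q_n(z\pm1)\le Aq_n(z)$ for all $z$, where $A=q(0)/q(1)$. Comparing permanents term by term gives $\av{\eta_x^2\bar\eta_y^2}\le A^{4R}\av{\phi_x^2\bar\phi_y^2}$. Recall that $\av{\cos2(\theta_x-\theta_y)|\rho}\in[0,1]$. By the Cauchy--Schwarz inequality and Proposition \ref{repr},
\[
\av{\phi_x^2\bar\phi_y^2}\le\av{\rho_0^8}^{1/2}\big(2\P_n(x\con y)\big)^{1/2}.
\]
Averaging over $x,y$ gives $(1-g)^2/4\le CA^{4R}(\chi_n/n)^{1/2}$ with an absolute constant $C$. So there are macroscopic cycles.

The bound $\P_n(x\con y)\le1/2$ is immediate from Proposition \ref{repr}. For the lower bound, use $|m_V|^2\le\avg\rho_z^2$ and \eqref{expmom} with $t_z=t=n^{-1/2}$. They give $\av{(|m_V|^2-1-q(0))_+}=o(1)$. Together with \eqref{lro} and $q(0)\le g$, this shows that $|m_V|^2<1/2$ has probability at most $4g+o(1)$. We shall use repeatedly that
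\begin{equation}\label{phase}
\big|z/|z|-w/|w|\big|\le2|z-w|/|w|\qquad\text{for nonzero complex }z,w.
\end{equation}
It implies $\av{|e^{i\theta_x}-m_V/|m_V||^2}\le8g+16g+o(1)$. Since $1-\cos2(\theta_x-\theta_y)\le2|e^{i\theta_x}-e^{i\theta_y}|^2$, we get $\P_n(x\con y)\ge1/2-96g-o(1)$.

(iii) Replace the cycle through $0$ by fixed points. This shows that it has length $j\ge2$ with probability at most $((1-q_n(0))/q_n(0))^j$. The ratio is at most $(1-q(0))/q(0)<1$.
\end{proof}

\subsection{Power-law jumps}

From now on $q$ is given by \eqref{power}. Unless stated otherwise, $W\ge1$ and the constants $c,C$ depend only on $\alpha$. The symbol $o(1)$ denotes a quantity that tends to zero when first $n\to\infty$ and then $W\to\infty$. Note that $q(0)$ is of order $1/W$.

\begin{lema}\label{pl}
(a) For $|k|\le\pi$ we have $\psi(k)\ge c\max\{(W|k|)^\alpha,(Wk)^2\}$.

(b) For $R\ge W$ we have $\sum_{x\neq0}J_n(x)\min\{1,|x|^2/R^2\}\le C(W/R)^\alpha$. For $|x|\ge2W$ we have $J_n(x)\le CW^\alpha|x|^{-1-\alpha}$.

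(c) Let $\alpha=1$ and $W\to\infty$. Then $\psi(k)/(W|k|)\to\pi/2$ if $Wk\to0$, and $x^2J(x)/W\to1/2$ if $x/W\to\infty$.

(d) $\av{|\rho_0^2-1|}=o(1)$.
\end{lema}

\begin{proof}
(a) Direct summation shows that $1-\hat q(k)$ is comparable to $(W|k|)^\alpha$ for $W|k|\le1$. The second differences of $q$ are nonnegative away from $0$, so the sum of their absolute values is $4(q(0)-q(1))\le C/W^2$. Hence $\hat q(k)\le C(Wk)^{-2}$. These two facts and the monotonicity of $\psi$ give (a).

(b) We have $\psi(k)\le C(W|k|)^\alpha$ for $|k|\le c/W$. Averaging over $k\in[0,c/R]$ gives the first bound for $J$. The second follows by taking $R=|x|/2$, because $J$ is nonincreasing. Both bounds survive periodization.

(c) The normalizing constant in \eqref{power} is asymptotic to $2W$. So $(1-\hat q(k))/(W|k|)$ is asymptotic to a Riemann sum converging to $\frac12\int_\R(1-\cos y)y^{-2}dy=\pi/2$. This proves the first limit.

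Now let $R/W\to\infty$. The L\'evy exponent $(R/W)\psi(k/R)$ converges to $\pi|k|/2$ for every $k$. By the continuity theorem for infinitely divisible laws \cite[Theorem 8.7]{Sa}, the L\'evy measure $(R/W)\sum_xJ(x)\delta_{x/R}$ converges vaguely on $\R\setminus\{0\}$ to $dy/(2y^2)$. Since $J$ is monotone, $R^2J(R)/W\to1/2$.

(d) Let $B$ be an interval of fixed length containing $0$. By \eqref{ir} and (a), $\av{|\phi_0-\phi_x|^2}\le Cx^2/W^2$. Hence $\av{|\rho_0^2-\avg_B\rho_z^2|}=o(1)$. The mean of $\avg_B\rho_z^2$ is at least $1$. By \eqref{block}, the mean of $(\avg_B\rho_z^2-1-\va/2)_+$ is at most $8/(\va|B|)$ for large $W$. Let $|B|\to\infty$ and then $\va\to0$.
\end{proof}

We next apply Lemma \ref{ms} with a logarithmic profile, as was done for long-range rotors in \cite{MMR}.

\begin{lema}\label{logprofile}
Let $1\le\alpha<2$. There is $C_0$ such that for $R\ge C_0W$, $0<\gamma\le3/4$ and $j\ge1$,
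\[
\av{\cos j(\theta_0-\theta_x)}\le\Big(1+\frac{|x|}R\Big)^{-j\gamma}\exp\Big(C\gamma^2\sum_{|u|\le|x|}\Big(\frac W{R+|u|}\Big)^\alpha\Big).
\]
\end{lema}

\begin{proof}
Take $a_u=\gamma\log(R+\min\{|u|,|x|\})$ and $C_0\ge4$. Fix $u$ and put $R'=R+|u|$. For $y\ge1$,
\[
\cosh(\gamma\log y)-1\le C\gamma^2\min\{(y-1)^2,y^{7/8}\}.
\]
If $R+|v|\ge R'/2$, then $|a_u-a_v|\le\gamma\log(1+2|u-v|/R')$. By Lemma \ref{pl}(b), these $v$ contribute at most $C\gamma^2(W/R')^\alpha$ to $t_u$. For the other $v$ we have $|u-v|\ge R'/2$, and they contribute at most
\[
C\gamma^2W^\alpha(R')^{-1-\alpha}\sum_{|v|<R'}\Big(\frac{R'}{R+|v|}\Big)^{7/8}\le C\gamma^2(W/R')^\alpha .
\]
Thus $t_u\le C\gamma^2(W/R')^\alpha$, which is at most $1/2$ when $C_0$ is large. Since $a$ is constant on $\{|u|\ge|x|\}$, we have $\sum_{|u|>|x|}t_u\le\sum_{|u|\le|x|}t_u$. Now apply Lemma \ref{ms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}, except for the limit in (ii)]
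(i) As $W\to0$ we have $q(0)\to1$. For $W\ge1$, Lemma \ref{pl}(a) gives $g\le C/W$. Both claims now follow from Theorem \ref{thmA}.

(iii) Lemma \ref{logprofile} with $R=C_0\xi$, $\gamma=3/4$ and $j=2$ gives the pointwise bound, because $W^\alpha\xi^{1-\alpha}=1$. Summing it gives $\chi_n\le C\xi$. In the other direction, \eqref{ir} and Lemma \ref{pl}(a) give
\[
\limsup_n\av{|\phi_0-\phi_x|^2}\le\frac1\pi\int_{-\pi}^\pi\frac{1-\cos kx}{\psi(k)}dk\le\frac CW+C\Big(\frac{|x|}\xi\Big)^{\alpha-1}.
\]
By Lemma \ref{pl}(d) and \eqref{phase}, $\liminf_n\P_n(0\con x)\ge1/4$ for $|x|\le c\xi$ and large $W$. For bounded $W$ it suffices that $\chi_n\ge1$.

(ii) Fix $W\ge1$ and use Lemma \ref{logprofile} with $j=1$, $R=C_0W$ and $\gamma=c/W$ for a small $c$. It gives a power-law bound on $\av{\cos(\theta_0-\theta_u)}$, uniformly in $n$. The Cauchy--Schwarz inequality turns it into $S(0,u)\le C_W(1+|u|)^{-\delta}$ for some $\delta=\delta(W)\in(0,1)$. By Lemma \ref{pl}(b), the interval $\Lambda=[-L,L]$ satisfies
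\[
\kappa(\Lambda)\le C_W\sum_{|u|\le L}\frac{(1+|u|)^{-\delta}}{1+L-|u|}\le C_WL^{-\delta}\log L.
\]
For large $L$, Lemma \ref{simon} applies and gives $\chi^+(W)<\infty$.
\end{proof}

\section{The main tool. Decay of the magnetization in the Cauchy case}\label{tool}

In the rest of the paper $\alpha=1$. In this section we fix the moduli $\rho$ and work with the rotor model. For $L\ge1$ let $\Lambda(z,L)=\{u:|u-z|\le L\}$. Let $U_{z,L}$ be the conditional mean of $e^{i\theta_z}$ given the angles outside $\Lambda(z,L)$, and put
\[
M(z,L)=\sup|U_{z,L}|,
\]
where the supremum is over those angles. By the tower property, $M(z,L)$ is nonincreasing in $L$.

Fix $\va\in(0,1/20]$. We always assume that $W$ is large in terms of $\va$, and that $n$ is large in terms of $W$. Let $\GG$ be the event that
\begin{enumerate}
\item[(G1)] $\rho_z^2\le W^2+4\log(1+|z|)$ for all $z\in V$;
\item[(G2)] $\avg_{z\in B}\rho_z^2\le1+\va$ for every interval $B\subset[-e^{16W},e^{16W}]$ of length $\lceil W^2\rceil$.
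\end{enumerate}
By Lemma \ref{moduli}, \eqref{block} and a union bound, $\av{1_{\GG^c}}\le e^{-W}$.

\begin{prop}\label{upper}
On $\GG$, for all $|z|\le e^{14W}$ and $t\ge0$,
\[
M(z,e^{tW})^2\le\Big(1-\frac t{\pi^2}\Big)_++6\va,\qquad M\big(z,e^{(1+5\va)\pi^2W}\big)\le W^{-10}.
\]
\end{prop}

The proof iterates the following lemma. It refines the classical Bogoliubov inequality \cite{Me} by using the magnetization lost on smaller scales twice, in the observable and in the cost of a rotation. Put $D=e^{\sqrt W}$.

\begin{lema}\label{step}
Let $W^{-1/2}\le\tau\le\va$ and $L\ge1$. Put $T=(1+3\va)\pi^2W\tau$ and $L'=D^3e^TL$. Suppose that $\GG$ holds, that $|z|+L'\le e^{15W}$, and that $M(u,L)\le M\le1$ for all $|u-z|\le L'/2$. Then
\[
M(z,L')^2\le\frac{M^4}{M^2+\tau}+W^{-50}.
\]
\end{lema}

\begin{proof}
We first record two consequences of (G1) and Lemma \ref{pl}(b). For $|u|\le e^{16W}$ and $2W\le R\le e^{16W}$,
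\begin{equation}\label{tail}
\rho_u\le2W,\qquad\sum_{v:\,|v-u|>R}K_{uv}\le CW^3/R .
\end{equation}
For the second bound, note that $\rho_v\le2W+2\sqrt{\log(1+|u-v|/R)}$. From now on we measure positions from $z$, so that $z=0$.

Fix the angles outside $\Lambda(0,L')$, and let $E'$ be the conditional expectation. After a global rotation we may assume that $E'e^{i\theta_0}=m\ge0$. Put $L_1=D^2L$ and $L_2=e^TL_1$, so that $L'=DL_2$. Define
\[
f_u=\begin{cases}1,&|u|\le L_1,\\ T^{-1}\log(L_2/|u|),&L_1\le|u|\le L_2,\\0,&|u|\ge L_2,\end{cases}
\qquad\partial=\sum_uf_u\frac{\partial}{\partial\theta_u}.
\]
Integration by parts gives $E'[\partial F]=E'[F\,\partial H]$ for smooth $F$. Taking $F=\sin\theta_0$ and $F=\partial H$, we get
\[
m=E'[\sin\theta_0\,\partial H],\qquad{\cal I}:=E'(\partial H)^2=\sum_{\{u,v\}}K_{uv}(f_u-f_v)^2E'\cos(\theta_u-\theta_v).
\]

In $\partial H=\sum K_{uv}(f_u-f_v)\sin(\theta_u-\theta_v)$, the only terms involving $\Lambda(0,L)$ have $|u|\le L$ and $|v|>L_1$. By \eqref{tail}, their total size is at most $\eta=CW^3/D^2$. In the remaining terms we may replace $\sin\theta_0$ by ${\rm Im}\,U_{0,L}$. Since $|U_{0,L}|\le M$ and $E'{\rm Re}\,U_{0,L}=m$, we have $E'({\rm Im}\,U_{0,L})^2\le M^2-m^2$. The Cauchy--Schwarz inequality gives
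\begin{equation}\label{ward}
m\le\sqrt{(M^2-m^2)\,{\cal I}}+2\eta .
\end{equation}

We claim that
\begin{equation}\label{stiff}
{\cal I}\le M^2/\tau+W^{-100}.
\end{equation}
To prove this, divide the pairs with $f_u\ne f_v$ into three classes.

\emph{Pairs with an endpoint outside $\Lambda(0,L'/2)$.} The other endpoint is in $\Lambda(0,L_2)$. By \eqref{tail}, these pairs contribute at most $CL_2W^3/L'=CW^3/D$.

\emph{Remaining pairs with $|u-v|\le DL$.} Here $|u|\ge L_1/2$ and $|f_u-f_v|\le2|u-v|/|u|$. By Lemma \ref{pl}(b), they contribute at most
\[
CW^2\sum_{|u|\ge L_1/2}u^{-2}\sum_{0<|x|\le DL}x^2J_n(x)\le CW^2\cdot L_1^{-1}\cdot WDL=CW^3/D .
\]

\emph{Remaining pairs with $|u-v|>DL$.} The boxes $\Lambda(u,L)$ and $\Lambda(v,L)$ are disjoint subsets of $\Lambda(0,L')$. The sum of the couplings between them is at most $CW^3/D^2$. Let $\tilde U$ be $U_{u,L}$ evaluated with all angles in $\Lambda(v,L)$ set to zero. Then $|\tilde U|\le M$ and $|\tilde U-U_{u,L}|\le CW^3/D^2$. Conditioning first outside $\Lambda(u,L)$ and then outside $\Lambda(v,L)$, we obtain
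\[
|E'e^{i(\theta_u-\theta_v)}|\le\big|E'[\tilde U\,\bar U_{v,L}]\big|+CW^3/D^2\le M^2+CW^3/D^2 .
\]
By Lemma \ref{pl}(c) and $2\rho_u\rho_v\le\rho_u^2+\rho_v^2$, the sum of $K_{uv}(f_u-f_v)^2$ over this class is at most
\begin{equation}\label{class3}
(1+\va)\frac W2\sum_{|u|\le L'/2}\rho_u^2\,\Gamma(u),\qquad\Gamma(u)=\sum_{v\in\Z\setminus\{u\}}\frac{(f_u-f_v)^2}{(u-v)^2}.
\end{equation}
We have
\[
T^2\Gamma(u)\le\begin{cases}C/L_1,&|u|<L_1,\\(\pi^2+o(1))/|u|,&L_1\le|u|\le L_2,\\CL_2/u^2,&|u|>L_2.\end{cases}
\]
In the middle range, use $T|f_u-f_v|\le|\log|v/u||$ for $v\neq0$ and compare with the integral
\[
\int_\R\frac{\log^2|y|}{(1-y)^2}dy=\frac{2\pi^2}3+\frac{\pi^2}3=\pi^2 .
\]
The term $v=0$ is at most $T^2/u^2$, which is negligible. In the first range only $|v|>L_1$ contribute; for them $T|f_u-f_v|\le\log(|v|/L_1)$ and $|u-v|\ge|v|-L_1$. In the last range only $|v|<L_2$ contribute; for them $T|f_u-f_v|\le\min\{T,\log(L_2/|v|)\}$ and $|u-v|\ge|u|(1-|v|/L_2)$.

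Within each range the majorant of $T^2\Gamma$ changes by a factor $1+o(1)$ over an interval of length $\lceil W^2\rceil$. By (G2), and since $T\ge\sqrt W$, the expression \eqref{class3} is at most
\[
(1+\va)^2(1+o(1))\frac W{2T^2}(2\pi^2T+C)\le(1+3\va)\frac{\pi^2W}T=\frac1\tau .
\]
Since $D$ exceeds every fixed power of $W$, this proves \eqref{stiff}.

From \eqref{ward} and \eqref{stiff} we get $m^2\le(M^2-m^2)M^2/\tau+2W^{-100}$. Solving for $m^2$ and taking the supremum over the outside angles proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Let $y_i=(1+\va)^{-i}$, $\tau_i=\max\{\va y_i,W^{-1/2}\}$ and $s=\lceil21\log W/\log(1+\va)\rceil$. Define scales by
\[
R_0=1,\qquad R_{i+1}=D^3\exp\big((1+3\va)\pi^2W\tau_i\big)R_i .
\]
The function $x\mapsto x^2/(x+\tau_i)$ is increasing and $1$-Lipschitz, and its value at $y_i$ is at most $y_{i+1}$. By Lemma \ref{step} and induction,
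\[
M(z,R_i)^2\le y_i+iW^{-50}\qquad\text{for }i\le s\text{ and }|z|+R_i\le e^{15W}.
\]
Since $\sum_{j<i}\va y_j=(1+\va)(1-y_i)$, for $i\le s$ we have
\[
\log R_i\le(1+3\va)(1+\va)\pi^2W(1-y_i)+O(\sqrt W\log W).
\]
In particular $R_s\le e^{(1+5\va)\pi^2W}\le e^{13W}$. As $y_s\le W^{-21}$, the second bound follows.

For the first bound, let $i\le s$ be maximal with $R_i\le e^{tW}$. The case $i=s$ is done. If $i<s$, the last display applied to $R_{i+1}$ gives $y_{i+1}\le1-t/\pi^2+4.5\va$. Finally $y_i\le y_{i+1}+\va$.
\end{proof}

\section{Cycle lengths in the Cauchy case}\label{cauchy}

\subsection{Block averages}

Put $r(t)=(1-t/\pi^2)^{1/2}$. We show that the modulus of a block average on the scale $e^{tW}$ is close to $r(t)$. Proposition \ref{upper} gives the upper bound. For the lower bound we need to control the fluctuations between two scales in all directions simultaneously. The direction transverse to the block average is random, so an estimate in a fixed direction would not suffice.

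\begin{lema}\label{fluct}
Let an interval $B$ be divided into intervals $B'$ of equal length, with $W^{-1}\log(|B|/|B'|)\to\tau\in(0,\infty)$. Put $Y_{B'}=m_{B'}-m_B$ and $\Xi_e=\avg_{B'}({\rm Re}\,\bar eY_{B'})^2$. Then, uniformly in $B'$,
\[
\av{|Y_{B'}|^3}\le C\tau^{3/2}+o(1),\qquad\Big\langle\Big(\max_{|e|=1}\Xi_e-\frac\tau{\pi^2}\Big)_+\Big\rangle=o(1).
\]
\end{lema}

\begin{proof}
We have $Y_{B'}=(h,\phi)$ with $h=1_{B'}/|B'|-1_B/|B|$, and
\[
|\hat h(k)|\le\min\Big\{C|B||k|,\ 1+\frac C{|B||k|},\ \frac C{|B'||k|}\Big\}.
\]
By Lemma \ref{pl}, $\psi(k)\ge cW|k|$ for all $k$, and $\psi(k)\ge(1-o(1))\pi W|k|/2$ for $|k|\le W^{-2}$. The range $|k|\ge W^{-2}$ contributes $O(W^{-1}\log W)$ to \eqref{ir}. Hence
\begin{equation}\label{var}
\tfrac12(h,\LL^{-1}h)\le\frac{\log(|B|/|B'|)}{\pi^2W}+o(1)=\frac\tau{\pi^2}+o(1).
\end{equation}
The third moment bound now follows from \eqref{gd}.

Let $\Pi$ be the orthogonal projection onto the functions that are supported in $B$, are constant on each $B'$ and have sum zero. Then $\Xi_e=\|\Pi\phi^e\|_2^2/|B|$. Put $\Sigma=\Pi\LL^{-1}\Pi/(2|B|)$. By \eqref{var}, $\tr\Sigma\le\tau/\pi^2+o(1)$. A unit vector $f$ in the range of $\Pi$ satisfies $|\hat f(k)|\le|B|^{3/2}|k|$. Splitting the sum in \eqref{ir} at $|k|=1/|B|$ therefore gives $\|\Sigma\|\le C/W$.

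Let $\omega$ be a standard real Gaussian vector, independent of $\phi$, and let $\lambda=\sqrt W$. By \eqref{gd},
\[
\av{e^{\lambda\Xi_e}}=E_\omega\big\langle\exp\big(\sqrt{2\lambda/|B|}\,(\Pi\omega,\phi^e)\big)\big\rangle\le E_\omega e^{\lambda(\omega,\Sigma\omega)}=\det(I-2\lambda\Sigma)^{-1/2}\le e^{\lambda(\tau/\pi^2+o(1))}.
\]
Thus $\av{(\Xi_e-\tau/\pi^2)_+}=o(1)$ for each $e$. Since $\Xi_e$ is a nonnegative quadratic form in $e\in\R^2$, its maximum over the circle is approximated, within a factor arbitrarily close to $1$, by the maximum over a fixed finite set.
\end{proof}

For an interval $B$ of length $L$, with $W^{-1}\log L\to t\in(0,\pi^2)$, we shall use the following subdivision. Fix an integer $s$ and put $\tau=t/s$ and $r_i=r(i\tau)$. Let $L_i=\lfloor e^{\tau W}\rfloor^i$ for $0\le i<s$, and let $L_s$ be the largest multiple of $L_{s-1}$ not exceeding $L$. Then $L_s/L\to1$, so we may replace $B$ by an interval of length $L_s$. We divide it successively into blocks of lengths $L_{s-1},\ldots,L_0=1$. Lemma \ref{fluct} applies to each step. In the rest of this section $C$ may depend on $t$, but not on $s$.

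\begin{prop}\label{radius}
If $B$ is an interval with $W^{-1}\log|B|\to t\in(0,\pi^2)$, then $\av{\,||m_B|-r(t)|\,}=o(1)$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{envelope}
\av{(|m_B|-r(t))_+}=o(1).
\end{equation}
By translation invariance we may assume that $B$ starts at $0$. Put $R=\lfloor|B|/W^{10}\rfloor$. Fix $\va$, a direction $e$, and moduli in $\GG$. By Proposition \ref{upper}, $M(z,R)\le r(t)+C\sqrt\va$ for $z\in B$.

Divide $B$ into residue classes modulo $R+1$, and reveal the angles of one class from left to right. The conditional mean of $\phi_z^e$, given the earlier angles in its class, is at most $\rho_zM(z,R)$. The differences between $\phi^e_z$ and these conditional means are martingale increments bounded by $4W$. Each class has about $W^{10}$ elements. So the average of these differences over $B$ has $L^2$ norm $O(W^{-4})$. By (G2), $\avg_B\rho_z\le1+\va+o(1)$. The event $\GG^c$ is negligible by the Cauchy--Schwarz inequality. Therefore
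\[
\av{({\rm Re}\,\bar em_B-r(t)-C\sqrt\va)_+}=o(1).
\]
Taking a fine finite set of directions and letting $\va\to0$ proves \eqref{envelope}.

For the lower bound, put $\delta=r(t)/2$. Fix a smooth convex radial function $\Phi$ on $\R^2$ with $\Phi(z)=|z|$ for $|z|\ge\delta$. Then $\Phi\le\delta$ on the disc $|z|\le\delta$, and the second and third derivatives of $\Phi$ are bounded. Since $\Delta\Phi(z)=1/|z|$ for $|z|\ge\delta$, we have
\begin{equation}\label{lap}
\Delta\Phi(z)\le\frac1r+C(r-\Phi(z))_+\qquad\text{for all }z\text{ and }2\delta\le r\le1 .
\end{equation}
Use the subdivision described above. Let $m_i$ be the average of $\phi$ over a block of length $L_i$, and put $d_i=r_i-\av{\Phi(m_i)}$. By Lemma \ref{pl}(d), $d_0=o(1)$. By \eqref{envelope}, $\av{(r_i-\Phi(m_i))_+}=d_i+o(1)$ for $i\ge1$.

Consider a block $A$ of length $L_{i+1}$ and its sub-blocks $A'$ of length $L_i$. We have $\avg_{A'}Y_{A'}=0$, and the Hessian of $\Phi$ is positive semidefinite. Taylor's formula gives
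\[
\avg_{A'}\Phi(m_{A'})\le\Phi(m_A)+\frac12\Delta\Phi(m_A)\max_e\Xi_e+C\avg_{A'}|Y_{A'}|^3 .
\]
Take expectations and use Lemma \ref{fluct} and \eqref{lap}:
\[
\av{\Phi(m_i)}\le\av{\Phi(m_{i+1})}+\frac\tau{2\pi^2r_{i+1}}+C\tau d_{i+1}+C\tau^{3/2}+o(1).
\]
Since $r_i-r_{i+1}=\tau/(2\pi^2r_{i+1})+O(\tau^2)$, this yields
\[
(1-C\tau)d_{i+1}\le d_i+C\tau^{3/2}+o(1).
\]
For large $s$, iteration gives $d_s\le C\sqrt\tau+o(1)$. Since $s$ is arbitrary, $\av{(r(t)-\Phi(m_B))_+}=o(1)$. As $\Phi\le\delta$ on the disc of radius $\delta$ and $\Phi(z)=|z|$ outside it, this and \eqref{envelope} prove the proposition.
\end{proof}

\subsection{Connection probabilities and the mean cycle length}

\begin{proof}[Proof of Theorem \ref{thmC}]
For $B=[1,L]$ put $\Theta_B=\avg_{z\in B}e^{2i\theta_z}$. By Proposition \ref{repr},
\[
\frac1{L^2}\sum_{x,y\in B}\P_n(x\con y)=\frac12\av{|\Theta_B|^2}+\frac1{2L}.
\]
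Let first $t<\pi^2$, and use the same subdivision as before. Write $\sigma_A=m_A/|m_A|$. For a block $A$ of length $L_{i+1}$ and a sub-block $A'$ of length $L_i$, put $\zeta_{A'}=\sigma_{A'}\bar\sigma_A$. We have $|m_A|=\avg_{A'}|m_{A'}|\zeta_{A'}$. By Proposition \ref{radius}, and by Lemma \ref{pl}(d) when $i=0$,
\[
\Big\langle\Big|\avg_{A'}\zeta_{A'}-\frac{r_{i+1}}{r_i}\Big|\Big\rangle=o(1).
\]
By \eqref{phase}, Proposition \ref{radius} and Lemma \ref{fluct}, $\av{|\zeta_{A'}-1|^3}\le C\tau^{3/2}+o(1)$. For $|\zeta|=1$ we have $(\zeta-1)^2=-\zeta|\zeta-1|^2$, so
\[
\zeta^2=1+2(\zeta-1)-2(1-{\rm Re}\,\zeta)+O(|\zeta-1|^3).
\]
Since $1-4(1-r_{i+1}/r_i)=(r_{i+1}/r_i)^4+O(\tau^2)$, averaging over $A'$ gives
\[
\Big\langle\Big|\avg_{A'}r_i^4\sigma_{A'}^2-r_{i+1}^4\sigma_A^2\Big|\Big\rangle\le C\tau^{3/2}+o(1).
\]
For a single site $z$ we have $r_0^4\sigma_{\{z\}}^2=e^{2i\theta_z}$. Adding the errors of the $s$ steps, we find that $\av{\,||\Theta_B|-r(t)^4|\,}\le C\sqrt\tau+o(1)$. As $s$ is arbitrary,
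\[
\av{|\Theta_B|^2}=r(t)^8+o(1)=(1-t/\pi^2)^4+o(1).
\]

If $t\ge\pi^2$, divide $B$ into blocks of length $\lfloor e^{t'W}\rfloor$ with $0<t'<\pi^2$, and a negligible remainder. The triangle inequality in $L^2$ gives $\av{|\Theta_B|^2}\le r(t')^8+o(1)$. It remains to let $t'\uparrow\pi^2$.
\end{proof}

\begin{proof}[Proof of the limit in Theorem \ref{thmB}(ii)]
For every $L\le n$ we have $\chi_n\ge L^{-1}\sum_{x,y=1}^L\P_n(x\con y)$. So Theorem \ref{thmC} gives $\liminf_WW^{-1}\log\chi^-(W)\ge t$ for every $t<\pi^2$.

For the upper bound fix $\va$, and put $L=e^{(1+5\va)\pi^2W}$ and $\Lambda=\Lambda(0,DL)$. If $|u|>L$, then $|\av{e^{i(\theta_0-\theta_u)}|\rho}|\le M(0,L)$. By Proposition \ref{upper} and the bound on the probability of $\GG^c$,
\[
S(0,u)\le2W^{-10}+Ce^{-W/2}\le3W^{-10}\qquad\text{for }|u|>L .
\]
Lemma \ref{pl}(b) gives $\sum_{x\ne0}J_n(x)\le CW^2$, and hence
\[
\sum_{u\in\Lambda,\,v\notin\Lambda}J_n(u-v)\le\sum_{x\ne0}J_n(x)\min\{|x|,|\Lambda|\}\le CW^3+CW\log|\Lambda|\le CW^3 .
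\]
For $|u|\le L$ we use $S\le2$ and $\sum_{v\notin\Lambda}J_n(u-v)\le CW/(DL)$. Altogether
\[
\kappa(\Lambda)\le CW/D+CW^{-7}\le1/2
\]
for large $W$. By Lemma \ref{simon}, $\chi^+(W)\le CWDL$. Therefore $\limsup_WW^{-1}\log\chi^+(W)\le(1+5\va)\pi^2$, and $\va$ is arbitrary.
\end{proof}

\end{document}
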